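# The Caffarelli–Kohn–Nirenberg dimension bound is sharp for smooth forces

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every compact porous subset of a line, we construct a solution of the three-dimensional Navier–Stokes equations that starts from rest, has a smooth compactly supported force, and blows up exactly on that set. Such sets can have any Hausdorff dimension below one. Hence the exponent 1 in the Caffarelli–Kohn–Nirenberg theorem, and in its MHD versions, cannot be lowered. The same examples show that the exponent 2 in the energy class cannot be raised.

## 1. Introduction

Consider
$$\partial_tu+u\cdot\nabla u+\nabla p-\Delta u=f,\qquad \operatorname{div}u=0\qquad\text{in }\mathbb R^3. \tag{NS}$$
A space-time point is *singular* if $u$ is essentially unbounded in each of its neighbourhoods.

**Previous results.** Caffarelli, Kohn and Nirenberg [CKN] proved that, for divergence-free $f\in L^q$ with $q>5/2$, the singular set of a suitable weak solution has zero one-dimensional parabolic Hausdorff measure. He and Xin [HX] extended the theory to the MHD equations. Chamorro and He [CH] treated MHD with forces in parabolic Morrey spaces. The Hausdorff bound has been improved only by logarithmic factors [CL, LR1].

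Scheffer [S] (see also [Oż]) constructed singular sets of dimension close to one for the Navier–Stokes *inequality*. He does not obtain a force in the class of [CKN]. Galdi and Gazzola [GG] obtained countably many singular points with rough forces. The first blowup with a smooth force is due to OpenAI [O], and was explained and simplified by Lei and Ren [LR2, LR3]. That solution has one singular point, and disjoint copies give finitely many. To my knowledge, no singular set of positive dimension was known for a force covered by [CKN].

**New results.** A set $K\subset\mathbb R$ is *porous* if every interval contains a subinterval, of a fixed proportion of its length, that misses $K$. The self-similar Cantor sets of every dimension $d\in(0,1)$ are porous.

**Theorem 1.** *Let $K\subset\mathbb R$ be nonempty, compact and porous, and let $\Sigma=\{(0,0)\}\times K\times\{1\}$. There are $f\in C_c^\infty(\mathbb R^3\times(0,\infty))$ and a solution $(u,p)$ of* (NS) *such that:*

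1. *$(u,p)$ is smooth on $(\mathbb R^3\times[0,1])\setminus\Sigma$, has bounded support, and vanishes near $t=0$;*
2. *$u\in L^\infty(0,1;L^2)\cap L^2(0,1;H^1)$;*
3. *$u$ is unbounded near every point of $\Sigma$.*

**Corollary 2.**

(a) *For each $d\in(0,1)$ there is a suitable weak solution, with zero data and a $C_c^\infty$ force, whose singular set contains a Cantor set of dimension $d$. It satisfies*
$$u\notin L^\infty_tL^{3-d}_x,\qquad \nabla u\notin L^{(5-d)/2}_{t,x}.$$

(b) *There is a suitable weak solution on $\mathbb R^3\times(0,\infty)$, with zero data and a force in $\bigcap_kC^\infty([0,\infty);H^k)$, whose singular set has Hausdorff dimension exactly one.*

(c) *Both statements hold for suitable solutions of the MHD equations in the sense of* [CH].

The force is nonzero, and nothing is claimed for $f=0$. The examples in (c) have zero magnetic field.

**Method and credit.** We construct a slender axisymmetric vortex that solves (NS) up to a stress, and then supply the stress by unstable waves. This framework is due to [O]. So are the scaling, the five moments, the heat-flow exterior, the cone condition, the shear oscillation of §5.3, and the correction cycle of §6. The correction theorems in [O, LR2, LR3] assume self-similar geometry and a stress supported away from the axis. Neither holds here, so we prove what we need.

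The main new ingredient is a vortex that can branch. Its collapsing parts draw energy from the holes of $K$ and expel core volume into them (§2, §4.1). A fast oscillation in time reduces a pointwise dissipation constraint to a one-dimensional energy inequality (§4.4). Finally, the stress is allowed to reach the axis, so no analytic core is needed (§5.2).

Until §7 the blowup time is $t=0$, and the viscosity is a small constant $\nu$. We write $\mathrm{NS}(u,p)=\partial_tu+u\cdot\nabla u+\nabla p-\nu\Delta u$.

## 2. Transport into the holes of $K$

Let $0<h\le1/20$, $c=\frac12-h$ and $\tau=-t\ge0$. We work on $\{(z,t):t\le0\}\setminus(K\times\{0\})$. Fix a smooth $\chi:\mathbb R\to[0,1]$, equal to 1 on $[-\frac12,\frac12]$ and supported in $(-\frac34,\frac34)$.

Decompose $\mathbb R\setminus K$ into Whitney intervals $I$, with centres $z_I$ and $|I|\le\operatorname{dist}(I,K)\le4|I|$. Put $Z_I=(z-z_I)/|I|$ and $\tau_I=\tau/|I|^{1/c}$. For a small fixed $\epsilon_0>0$ define
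$$q=\tau+\epsilon_0\sum_I|I|^{1/c}\chi(Z_I)\chi(\tau_I).$$
Call $f(z,t)$ a *symbol of order $m$* if $|\partial_z^i\partial_t^jf|\le C_{ij}q^{m-ci-j}$ for all $i,j$. Then $q$ is a symbol of order 1, and
$$q\asymp\tau+\operatorname{dist}(z,K)^{1/c},\qquad -2\le q_t\le-\tfrac12 .$$
These bounds, and those in the next two lemmas, are uniform in $h$. For $0<\delta\le1$ let
$$R_\delta=\bigcup_I\{|Z_I|\le\tfrac18,\ \tau_I\le\delta\}.$$

**Lemma 2.1.** *If $f\ge0$ is a symbol of order $m$, there is a symbol $j\ge0$ of order $m+c$ with $j_z=f$ outside $R_\delta$.*

*Proof.* Take a partition of unity by symbols, subordinate to boundedly overlapping boxes of size $\eta q^c\times\eta q$ [H, §1.4]. Here $\eta$ is small in terms of $\delta$. To each box we assign a Whitney interval $I$ to its right, with length $\asymp q^c$ and at distance $O(q^c)$. We require $\tau_I\le\delta$ on the box, and that $q$ stays comparable along the segments $t=\text{const}$ from the box to $I$.

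If $\tau\le\sqrt\eta\,q$ at the centre of the box, take the second Whitney interval to the right of the one containing the centre. Otherwise $\tau\asymp q$ on the box. In that case apply porosity to $[z+Nq^c,z+2Nq^c]$ with $N$ large, and take the Whitney interval containing the centre of the hole.

Let $f_*$ be the piece of $f$ in the box. Let $b_I\ge0$ be a standard bump of integral one supported in $|Z_I|\le\frac18$. The function
$$\int_{-\infty}^z\Big(f_*-b_I\int f_*\,dz\Big)dz'$$
is nonnegative and supported between the box and $I$. These supports overlap boundedly, and the sum is the required $j$. ∎

Let $\Theta(x)=e^{-1/(3-x)}$ for $x<3$, and $\Theta(x)=0$ otherwise. Take a smooth $\beta\ge0$ with $\beta=0$ on $[-\frac14,\frac14]$ and $\beta\ge3$ outside $(-\frac13,\frac13)$. Then
$$g_\delta=\sum_I\Theta\big(\tau_I/\delta+\beta(Z_I)\big)$$
is a symbol of order 0. It satisfies $0\le g_\delta<1$, $\ q\,\partial_tg_\delta\gtrsim g_\delta$, and $g_\delta\gtrsim1$ on $R_\delta$.

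**Lemma 2.2.** *There are symbols $y_c,j_1,j_2$ of orders $1,c-1,c$ such that $q\lesssim y_c\le q$, the ratio $y_c/q$ is nondecreasing in $t$, and*
$$\partial_t\log y_c+\partial_zj_1\ge1/q,\qquad \partial_ty_c+\partial_zj_2\gtrsim1 .$$

*Proof.* Put $y_c=qe^{N(g_1-1)}$. The functions
$$q\,\partial_t\log y_c=q_t+Nq\,\partial_tg_1,\qquad e^N\partial_ty_c=e^{Ng_1}(q_t+Nq\,\partial_tg_1)$$
are bounded below by a constant $-C$ independent of $N$. They tend uniformly to $+\infty$ on $R_1$ as $N\to\infty$. Apply Lemma 2.1 to $(C+1)/q$ and to $C+1$, obtaining $j_1$ and $e^Nj_2$. Then fix $N$ large. ∎

**Lemma 2.3.** *Let $h$ be small. For every symbol $\Pi_1$ of order $2c-2$ there are symbols $\rho\asymp q^{1+h}$, $w_0$ and $\Pi\ge\Pi_1$, of orders $1+h$, $c-1$, $2c-2$, with*
$$\rho_t+(\rho w_0)_z\gtrsim q^h,\qquad \Pi_z-\partial_tw_0\gtrsim q^{c-2}.$$

*Proof.* For small $h$, the pair $\rho_1=q^hy_c$, $w_1=j_2/y_c$ satisfies the first inequality. Choose $\delta$ so small that $(\partial_t+w_1\partial_z)g_\delta\gtrsim g_\delta/q$.

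By Lemma 2.1 we can add a nonnegative symbol to $\Pi_1$ and obtain $\Pi$ with $\Pi_z-\partial_tw_1\ge q^{c-2}$ outside $R_\delta$. Put
$$w_0=w_1-N\sum_I|I|^{1-1/c}\chi(4Z_I)\,\Theta(1+\tau_I/\delta).$$
The time derivative of the sum is nonnegative, and is $\gtrsim q^{c-2}$ on $R_\delta$. So the second inequality holds for large $N$.

Where $w_0\ne w_1$ we have $\partial_zg_\delta=0$ and $g_\delta\gtrsim1$. Hence $(\partial_t+w_0\partial_z)g_\delta$ is nonnegative everywhere, and is $\gtrsim1/q$ on that set. Thus $\rho=\rho_1e^{N'g_\delta}$ satisfies the first inequality for large $N'$. ∎

## 3. Slender vortices

Use cylindrical coordinates, restrict to $q\le1$, and put
$$y=r^2/2,\qquad X=y/q,\qquad \varepsilon=q^h .$$
Symbols may now depend smoothly on $y\ge0$. They are estimated on bounded ranges of $X$, using the *normalized derivatives* $q\partial_y$, $q^c\partial_z$, $q\partial_t$.

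A *profile* is a pair of symbols $(\Omega,w)$ of orders $-1-h$ and $c-1$, with $\Omega>0$. It defines
$$\Gamma=2y\Omega,\quad M=\int_0^y\Gamma,\quad \psi=\int_0^yw,\quad p=-\int_y^\infty\Omega^2,$$
and the smooth divergence-free field $U=(U_r,U_\theta,U_z)=(-\psi_z/r,\ r\Omega,\ w)$. Set
$$A=-M_t-\partial_z\!\int_0^yw\Gamma+\psi_z\Gamma,\qquad B=-\psi_t-\partial_z\!\int_0^y(w^2+p)+\psi_zw. \tag{3.1}$$
The *total stress* and the *shear* are the following vectors in the $(\theta,z)$-plane:
$$\mathcal T=(A/r^2,\ B/r),\qquad s=(a,b)=(-r\Omega_r,\ -w_r).$$
Both have order $-1-h$.

**Convention for §§3–5.** Bounds such as $O(h)$ or $\gtrsim1$ refer to normalized quantities, obtained by dividing by $q^{\text{order}}$. Strict inequalities hold with margins that are uniform in $(z,t)$ and locally uniform in the radial variable.

Write $U_{\tan}=(U_\theta,U_z)$ and $\operatorname{Div}T=\big(r^{-2}\partial_r(r^2T_\theta),\ r^{-1}\partial_r(rT_z)\big)$. With $D_t=\partial_t+w\partial_z-\psi_z\partial_y$ we have $-A_y=D_t\Gamma$ and $-B_y=D_tw+p_z$. Therefore
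$$\mathrm{NS}(U,p)_{\tan}=-\operatorname{Div}(\mathcal T-\nu s)-\nu\partial_z^2U_{\tan}. \tag{3.2}$$
Integration by parts gives
$$\int_0^y(w^2+p)=\int_0^y(w^2-y\Omega^2)+yp. \tag{3.3}$$

Let $D=\mathcal T\cdot s=-A\Omega_y-Bw_y$ and $e=y\Omega^2+w^2/2$. A direct computation gives
$$\Omega D_t\Gamma+w(D_tw+p_z)=e_t+(w(e+p))_z-(\psi_z(e+p))_y.$$
So, if $\psi$ vanishes near $y=Y$,
$$\int_0^YD\,dy=-A\Omega\big|_{y=Y}-\int_0^Ye_t\,dy-\partial_z\int_0^Yw(e+p)\,dy. \tag{3.4}$$

Near the axis we write $\hat T=(T_\theta/r^2,\ T_z/r)$ for any tangential vector $T$. Thus $\hat s=-(\Omega_y,w_y)$, and
$$\hat{\mathcal T}\big|_{y=0}=\Big(\tfrac14\Omega^2\big[(1/\Omega)_t+(w/\Omega)_z\big],\ -\tfrac12\big[w_t+ww_z+p_z\big]\Big). \tag{3.5}$$

**The cone condition.** The profile is *unstable* where $|s|^2>2\Omega a>0$. This is the Leibovich–Stewartson criterion [LS]. It is *stable* where $|s|^2<2\Omega a$, that is, where $\Omega_y<0$ and $w_y^2<-\Omega_y\Gamma_y$. For $\nu\ge0$ consider the open condition
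$$a>0,\qquad \mathcal T\cdot s>\nu\max(|s|^2,2\Omega a),\qquad (\mathcal T\times s)^2<2\Omega a\,|\mathcal T-\nu s|^2. \tag{$C_\nu$}$$
If $|s|^2\le2\Omega a$, the last inequality follows from the others. Where $w\equiv0$ and $a>0$, condition $(C_0)$ reads
$$A>0,\qquad -2y^2\Gamma_yB^2<\Gamma A^2. \tag{3.6}$$

**Moments.** The five *moments* are the integrals in $y$ of
$$\Gamma,\qquad w,\qquad w\Gamma,\qquad w^2-y\Omega^2,\qquad \Omega^2 .$$
For the first one, only its changes are used. A profile is *balanced* if the third and fourth moments over $(0,\infty)$ vanish.

A *patch* is an interval of $X$ carrying five fixed bump perturbations of $(\Gamma,w)$ on which the linearized moment map is uniformly invertible. This property survives small perturbations of the profile.

For example, suppose that $w=0$ and $\Gamma\propto y^{-9h}$ on $[X_p,2X_p]$. The linearized map integrates $\delta\Gamma$ against $1,-\Omega,\Omega/y$, and $\delta w$ against $1,\Gamma$. In each list these are distinct powers of $y$, so the interval is a patch. After rescaling it to $[1,2]$, the inverse has norm $O(1/h)$.

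By the implicit function theorem, the bumps can change the moments by any five sufficiently small symbols. The coefficients are symbols. They are small with their first derivatives if the prescribed changes are.

After modifying a profile to the left of the patch, we may therefore *restore the moments*. By (3.1) and (3.3), restoring the first four leaves $\mathcal T$ unchanged to the right of the patch. Restoring the fifth leaves $p$ and $\mathcal T$ unchanged to the left of the modification.

## 4. A profile satisfying $(C_0)$

We construct a balanced profile with a patch that satisfies $(C_0)$ on an interval $0<X<X_*$. For $X\ge X_*$ it will be a pure swirl independent of $z$. On the axis, both components of $\hat s$ and $\hat{\mathcal T}$ will be positive.

The parameters $G,\Gamma_*,\alpha_\infty,h$ below are chosen in this order.

### 4.1. The core

Let $G$ be smooth, with $G(0)=0$, $G''<0$ on $[0,1)$, and $G=1$ on $[1,\infty)$. We can make $m_*=\int_0^1(1-G)$ as small as we wish. For $y\le q$ put
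$$\Gamma=\Gamma_*q^{-h}G(x),\qquad x=y/y_c.$$
The functions $G'$ and $GG'/x$ are linearly independent. So we can let $\psi$ be a combination of two bumps in $x\in(0,1)$, with symbol coefficients independent of $\Gamma_*$, such that
$$\int\psi G'\,dx=m_*j_2,\qquad \int\psi\,\frac{GG'}x\,dx=\frac{y_cj_1}2 .$$
Since $(y\Omega^2+p)_y=\Omega\Gamma_y$, integration by parts gives
$$\int_0^{y_c}w\Gamma=-\Gamma_*q^{-h}m_*j_2,\qquad \int_0^{y_c}w(y\Omega^2+p)=-\tfrac14\Gamma_*^2q^{-2h}j_1 .$$
For $y_c\le y\le q$ we have $M=\Gamma_*q^{-h}(y-m_*y_c)$. Hence there
$$A=\Gamma_*q^{-h}\big[m_*(\partial_ty_c+\partial_zj_2)+O(h)\big]>0. \tag{4.1}$$
So (3.6) holds on this interval and slightly to its left. By (3.4),
$$\int_0^{y_c}D\,dy=\frac{\Gamma_*^2q^{-1-2h}}4\Big[q(\partial_t\log y_c+\partial_zj_1)+O(m_*)+O_G(\Gamma_*^{-2}+h)\Big]>0, \tag{4.2}$$
provided $m_*$ is small, $\Gamma_*$ is large and $h$ is small. For large $\Gamma_*$ the profile is also stable on $0\le x<1$. These conclusions do not depend on how the profile is continued.

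### 4.2. The outer region

Put $\lambda=h\log X$. Independently of all other parameters, choose $0<\lambda_0<\lambda_1<\lambda_2<\lambda_2+1<\lambda_*$ and smooth functions $\gamma,\phi$ of $\lambda$ such that:

- $\gamma\ge0$ is supported in $(\lambda_0,\lambda_1)$, and $\gamma'\le10$;
- $\phi$ is convex, equals $e^{-8\lambda}$ on $[0,\lambda_2+1]$, equals $\phi_*+e^{-1/(\lambda_*-\lambda)}$ just below $\lambda_*$, and equals a constant $\phi_*>0$ afterwards;
- $\int_0^\infty(\gamma^2-\frac12)\phi^2e^{-2\lambda}\,d\lambda=0$.

This is possible because $\int_0^\infty(100\lambda^2-\frac12)e^{-18\lambda}d\lambda>0$. Indeed, take $\gamma$ close to $10\lambda$, take $\lambda_2$ large, and then multiply $\gamma$ by a constant less than 1. Let $X_*=e^{\lambda_*/h}$.

Let $\alpha(\xi)$, with $\xi=\log X$, be smooth, zero near $\xi=0$, and equal to $\alpha_\infty\ge2$ for large $\xi$. Require $0\le\alpha'\le1/\alpha_\infty$. Put
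$$m_1(X)=X\Big(1-\int_0^{\log X}\alpha e^{-\xi}d\xi\Big).$$
Then $m_1-Xm_1'=\alpha$, $\ -X^2m_1''=\alpha'$, and $\frac12\le m_1'\le1$. For large $X$ we have $m_1=k_0X+\alpha_\infty$ with $k_0\in[\frac12,1]$. Put $\Gamma_1=k_0\Gamma_*$.

Let $\chi_1$ increase from 0 to 1 within $(1,2)$. For $X\ge1$ define
$$m=m_1+k_0\chi_1(X)\big(X^{1-h}\phi(\lambda)-X\big),$$
$$M=\Gamma_*q^{-h}\big(q\,m(X)-m_*y_c\big),\qquad \psi=\sqrt2\,\Gamma_1\,\vartheta(z,t)\,y^{c}\gamma(\lambda)\phi(\lambda).$$
These formulas join the core smoothly, and $a>0$ for small $h$.

We choose $\vartheta>0$ so that the fourth moment vanishes. In units of $\Gamma_1^2q^{-2h}/(2h)$, the outer parts of $\int w^2$ and $\int y\Omega^2$ are, respectively,
$$\vartheta^2\Big(\int\gamma^2\phi^2e^{-2\lambda}+O(h)\Big),\qquad \tfrac12\int\phi^2e^{-2\lambda}+O(h).$$
The errors here are independent of $(z,t)$. Also $\int_0^qy\Omega^2=\frac14\Gamma_*^2q^{-2h}(\log(q/y_c)+\text{const})$. Therefore
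$$\vartheta^2=\vartheta_0+h\vartheta_1\Big(\log\frac q{y_c}-4\Gamma_*^{-2}q^{2h}\int_0^{y_c}w^2\Big),$$
where $\vartheta_0=1+O(h)$ and $\vartheta_1>0$ are constants, and $\vartheta_1$ has an absolute bound. Since $q/y_c$ is nonincreasing in $t$, for large $\Gamma_*$ we obtain
$$-\tfrac18\le\omega:=-\frac{q\vartheta_t}{4h|q_t|}\le C. \tag{4.3}$$

Take the patch with $X_p=e^{\lambda_2/h}$. Use it to cancel the third moment and the term $\Gamma_*q^{-h}(\alpha_\infty q-m_*y_c)$ in $M$, leaving the other moments unchanged. At the scale of the patch, these defects are exponentially small in $1/h$, so the bumps are too. The profile is now balanced, and beyond the patch
$$\psi=0,\qquad M=\Gamma_1y^{1-h}\phi(\lambda). \tag{4.4}$$
We check $(C_0)$ in three ranges.

*Range $0\le\lambda\le\lambda_0$.* Here $w=0$ and $\Gamma\asymp1$. The function $m$ contributes $\Gamma_*q^{-h}|q_t|((1-h)m-Xm')$ to $A$. For $X\ge2$,
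$$(1-h)m-Xm'=\alpha+8hk_0X^{1-9h}+O(h\alpha_\infty).$$
Together with (4.1), this gives
$$A\gtrsim1+\alpha+hX,\qquad -y^2\Gamma_y\lesssim\alpha'+hX .$$
The outer part of (3.3) equals $q^{-2h}F(X)$, with $|F|\lesssim1+\log X$ and $|XF'|\lesssim1$. Hence $|B|\lesssim1+h\log X\lesssim1$.

These constants do not depend on $\alpha$, once $h$ is small. So (3.6) follows from
$$C(\alpha'+hX)<(1+\alpha+hX)^2,$$
with $C$ independent of $\alpha$. Take $\alpha_\infty>2C$. The inequality then holds where $\alpha=\alpha_\infty$. On the remaining bounded range of $X$ it holds for small $h$.

*Range $\lambda_0\le\lambda\le\lambda_2+1$.* The terms of (3.1) containing $z$-derivatives contribute $O(h^{-1}X^{-1/2})$ to $\mathcal T$. This is exponentially small in $1/h$. So are the contributions of the bumps and of the term in $M$ that is constant in $y$. Computing $M_t$ and $\psi_t$, we find
$$s=\Omega\big[(2,\gamma)+O(h)\big],\qquad \mathcal T=4h\Gamma\frac{|q_t|}q\big[(1,\mu)+O(h)\big],\qquad \mu=(2+\omega)\gamma-\frac{\gamma'}4 .$$
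At leading order, the last inequality in $(C_0)$ is $4+4\gamma\mu-\gamma^2>0$. By (4.3),
$$4+4\gamma\mu-\gamma^2\ge4-10\gamma+\tfrac{13}2\gamma^2\ge\tfrac2{13}.$$
This also gives $2+\gamma\mu>1$, so $\mathcal T\cdot s>0$.

*Range $\lambda_2+1\le\lambda<\lambda_*$.* By (4.4), $A\asymp hX|\phi'|$ and $-y^2\Gamma_y\asymp hX$. In particular the profile is unstable. Balance gives $B=\int_y^\infty p_z$, so convexity of $\phi$ yields
$$|B|\lesssim\int_X^\infty|\Gamma_z|\,\frac{dX'}{X'}\lesssim\int_\lambda^{\lambda_*}(|\phi'|+h\phi'')\lesssim|\phi'(\lambda)|. \tag{4.5}$$
Since $hX$ is large, (3.6) holds, with a uniform relative margin up to $X_*$.

We now fix $h$.

### 4.3. A filament on the axis

Apply Lemma 2.3 with $\Pi_1=-p|_{y=0}+q^{2c-2}$. Define $V>0$ by
$$V^2=w_0^2+2\Pi+2p|_{y=0}.$$
Then $V\asymp q^{c-1}$ and $\sup|w_0|/V<1$.

We use the Gold–Hoyle profile $F(x)=1/(1+2x)$. For small $\epsilon>0$ choose a compactly supported $F_1$, equal to 1 near 0, with $|F_1'|\le(1+\epsilon)|F'|$. With $\ell=\eta V\rho$, put
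$$\Omega^\sharp=\frac V\ell F(y/\ell^2),\qquad w^\sharp=\big[\epsilon VF+(w_0-\epsilon V)F_1\big](y/\ell^2).$$
Since $-\Omega^\sharp_y\Gamma^\sharp_y=V^2F'^2/\ell^4$, this profile is stable for small $\epsilon$. By the Cauchy–Schwarz inequality, a sum of stable profiles is stable.

Add $(\Omega^\sharp,w^\sharp)$ to our profile. Cut it off in $\frac14\le y/y_c\le\frac12$, where it is $O(\eta)$ with all derivatives. Then restore the first four moments.

As $\eta\to0$, the changes in $w$, $r\Omega$ and $p$ stay bounded and tend to zero away from the axis. The same holds for their $(z,t)$-derivatives. So the first four moments, and the integrals on the right of (3.4), change by $o(1)$. Stability for $y<y_c$, inequality (4.2), and $(C_0)$ near and beyond $y_c$ all persist.

On the axis we now have, as symbols,
$$\Omega=\frac{1+o(1)}{\eta\rho},\qquad w=w_0,\qquad p=-\tfrac12w_0^2-\Pi+o(1).$$
Moreover $\Omega_y<0$ and $w_y<0$ there. Fix a small $\eta$. By (3.5) and Lemma 2.3, both components of $\hat s$ and of $\hat{\mathcal T}$ are positive on the axis. In particular, $D>0$ for small $X>0$.

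### 4.4. Redistributing the dissipation

In the stable region, $(C_0)$ is just $D>0$. So far we know this near both ends of $(0,y_c)$, and on average by (4.2).

**Lemma 4.1.** *Let $f$ be a symbol of order $-\frac12-h$, supported where $y/y_c$ lies in a fixed compact subset of $(0,1)$. Suppose the profile is stable there, and fix a sign. Then there is a sequence of perturbations of $(M,\psi)$, supported in $\operatorname{supp}f$, such that:*

- *$\Omega,w,s$ change by $o(1)$;*
- *the moments and their first derivatives change by $o(1)$;*
- *$D$ changes by $\pm\partial_y(f^2)+o(1)$.*

*Proof.* Write $\mathbf m=(\delta M,\delta\psi)$, $\mathbf g=(\Omega_y,w_y)$ and $\mathcal N=\operatorname{diag}(1/(2y),1)$. The change in $\mathbf g$ is $(\mathcal N\mathbf m_y)_y$.

Take a partition $\sum\chi_n(q)^2=1$, with $\chi_n$ supported in $2^{-n-1}<q<2^{-n+1}$. Let $N_n$ alternate between 1 and 2. For large $k$ put
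$$\varphi_n=k^{11}2^nt\pm kN_n\log y,\qquad \mathbf m^1=\sum_n\frac{\sqrt2\,\chi_nf\,\cos\varphi_n}{\big(|\partial_t\varphi_n\,\partial_y\varphi_n|\ \mathbf g^\perp\!\cdot\mathcal N\mathbf g^\perp\big)^{1/2}}\ \mathbf g^\perp .$$
The amplitudes are $O(k^{-6})$. Since $\mathbf g^\perp\cdot\mathbf g=0$, we have $\mathbf m^1_t\cdot\mathbf g=O(k^{-6})$. Next,
$$\mathbf m^1_t\cdot(\mathcal N\mathbf m^1_y)_y=\partial_y(\mathbf m^1_t\cdot\mathcal N\mathbf m^1_y)-\tfrac12\partial_t(\mathbf m^1_y\cdot\mathcal N\mathbf m^1_y).$$
The nonoscillating part of this expression is $\pm\partial_y(f^2)+O(k^{-10})$. The remainder $H$ has amplitudes $O(k)$ and phases $2\varphi_n$ and $\varphi_n\pm\varphi_{n+1}$. Each of these phases has time frequency $\asymp k^{11}$ and radial frequency $\asymp k$.

Dividing each term of $H$ by $\Omega_y$ and by its time frequency, we obtain $\mathbf m^2=(m^2,0)$. Its amplitudes are $O(k^{-10})$, and $\mathbf m^2_t\cdot\mathbf g=-H+O(k^{-10})$.

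Let $\mathbf m=\mathbf m^1+\mathbf m^2$. Then $\mathbf g$ changes by $O(k^{-4})$. The phases do not depend on $z$, so by (3.1) the pair $(A,B)$ changes by $-\mathbf m_t+O(k^{-5})$. Hence $D$ changes by
$$\mathbf m_t\cdot\big(\mathbf g+(\mathcal N\mathbf m_y)_y\big)+O(k^{-4})=\pm\partial_y(f^2)+O(k^{-3}).$$

The moments are at most quadratic in $\mathbf m_y$. The linear terms, and the oscillating terms quadratic in $\mathbf m^1$, integrate to $O(k^{-\infty})$ by nonstationary phase in $y$. The nonoscillating terms quadratic in $\mathbf m^1$ are $O(k^{-10})$ as symbols. The remaining products are $O(k^{-14})$, and their first derivatives are $O(k^{-3})$. ∎

Let $\chi_0$ be a cutoff in $y/y_c$, supported in $(0,1)$ and equal to 1 except very near the endpoints. By (4.2), the function
$$D^*=(1-\chi_0)D+\chi_0\frac{\int\chi_0D\,dy}{\int\chi_0\,dy}$$
is positive on $(0,y_c]$. The primitive $\int_0^y(D^*-D)$ has compact support in $0<y/y_c<1$. It can therefore be written as $f_+^2-f_-^2$, with $f_\pm$ as in the lemma.

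Apply the lemma to $f_+$ and then to $f_-$, restoring the moments each time. The new $D$ is as close to $D^*$ as we wish. Stability persists, and nothing changes near the axis or beyond the patch. Between the core and the end of the patch, $\mathcal T$ changes by $o(1)$.

Thus $(C_0)$ holds on $(0,X_*)$, and the profile has all the properties announced at the start of §4.

## 5. The viscous background

Let $d=\min(X,X_*-X,1)$. We write $F=O^*(\zeta)$ if every normalized derivative of $F$ is $O(d^{-C}\zeta)$, where $C$ may depend on the derivative.

**Proposition 5.1.** *There are $\nu>0$ and a smooth weight $\zeta(X)>0$ on $(0,X_*)$, monotone near both endpoints and vanishing there to infinite order, with the following property. For small $q$ there exist a profile with a patch, a pressure $P$, and a tangential vector $T$ of order $-1-h$ such that:*

**(B1)** *For $X\ge X_*$, the pair $(U,P)$ equals a $z$-independent exact solution that is smooth on $\{r>0,\ t\le0\}$.*

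**(B2)** *On $(0,X_*)$ we have $T=O^*(\zeta)$ and $|T|\gtrsim d^C\zeta$. Moreover,*
$$a,\qquad |s|^2-2\Omega a,\qquad \frac{T\cdot s}{|T|},\qquad 2\Omega a-\frac{(T\times s)^2}{|T|^2}\qquad\text{are all }\gtrsim d^C.$$

**(B3)** *$\mathrm{NS}(U,P)=-\operatorname{Div}T+R$, where $R$ has order $-\frac32$ and is $O^*(\zeta)$. For some symbol $j_0$ of order $0$,*
$$\int r^2\,\mathrm{NS}(U,P)_\theta\,dr=0,\qquad \int r\,\mathrm{NS}(U,P)_z\,dr=\partial_zj_0 .$$

The proof occupies the rest of this section.

### 5.1. The outer edge

Put
$$M^\nu=\frac{\int_0^\infty e^{-x}x^h(y+2\nu\tau x)^{1-h}dx}{\int_0^\infty e^{-x}x^h\,dx}.$$
This function solves $M_t=2\nu(yM_{yy}-M_y)$, as one sees by integrating $\partial_x\big(e^{-x}x^{1+h}(y+2\nu\tau x)^{-h}\big)$. For a pure swirl, this equation says that $\mathcal T_\theta=\nu a$.

Add $\Gamma_1\phi_*(M^\nu-y^{1-h})$ to $M$, switched on by a fixed cutoff between the patch and $X_*$. Use the patch to retain balance and the axis pressure, leaving the first two moments alone. These changes are $O(\nu)$, and (B1) now holds.

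Near $X_*$ put $\zeta=\phi-\phi_*$, and let primes denote $\lambda$-derivatives. There $T=\mathcal T-\nu s$ satisfies $rT_z=B$ and
$$r^2T_\theta=\Gamma_1y^{-h}\Big[hX|q_t||\zeta'|+2\nu\big(h^2\zeta''-2h^2\zeta'-(1-h^2)\zeta\big)\Big].$$
The coefficient of $\nu$ is positive on a collar independent of $\nu$, and (4.5) still holds. So (3.6) holds with $r^2T_\theta$ in place of $A$, with a uniform relative margin. This gives $(C_\nu)$ and (B2) on the collar.

### 5.2. The axis

Suppose that near the axis the components of $\hat s$ are $\asymp1$, that the components of $\hat T$ are positive and comparable, and that
$$\hat{\mathcal T}_2\hat s_2>2\nu\Omega\hat s_1. \tag{5.1}$$
Then $(C_\nu)$ holds for small $X$, because
$$a\asymp X,\qquad T\cdot s\asymp X^{1/2}|T|,\qquad |T\times s|\lesssim X|T|. \tag{5.2}$$
Hence $(C_\nu)$ holds on an interval $(0,X_0]$ independent of small $\nu$. It survives small changes of $\Omega,\hat s,\hat{\mathcal T}$ there.

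Let $\hat s^0$ and $\hat{\mathcal T}^0$ be the values on the axis. Fix $\nu$ so small that:

- $(C_\nu)$ holds on all of $(0,X_*)$;
- $\hat{\mathcal T}^0-\nu\hat s^0$ has positive components;
- (5.1) holds on the axis both for $\hat s=\hat s^0$ and for $\hat s=\hat{\mathcal T}^0/\nu$.

We next make the stress vanish to infinite order on the axis. Keep the axis pressure fixed. The pressure that solves the radial equation exactly is $p+p_1$, where
$$p_1=-\tfrac12U_r^2-\nu\big(w_z-w_z|_{y=0}\big)-\int_0^r(\partial_t+w\partial_z-\nu\partial_z^2)U_r\,dr .$$
It satisfies $\mathrm{NS}(U,p+p_1)=-\operatorname{Div}(\mathcal T-\nu s+E)$, with
$$E=\Big(\frac{\nu M_{zz}}{r^2},\ \frac1r\Big[\nu\psi_{zz}-\partial_z\!\int_0^yp_1\Big]\Big).$$
The symbol $p_1$ has order $-1$, and $\hat E=O(\varepsilon^2)$ in the normalization of $\hat{\mathcal T}$.

Both $\hat{\mathcal T}$ and $\hat E$ are built from $\mathbf u=(\Omega,w)$ by products, $(z,t)$-derivatives and weighted averages over $[0,y]$. They involve no $y$-derivative. So the equation
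$$-\nu\mathbf u_y=\hat{\mathcal T}[\mathbf u]+\hat E[\mathbf u]$$
determines a formal Taylor series in $y$, with symbol coefficients, from the axis values. By Borel's lemma there is a symbol $\mathbf u^\flat$ with these axis values whose error $F^\flat=(\hat{\mathcal T}-\nu\hat s+\hat E)[\mathbf u^\flat]$ is flat at $X=0$, uniformly in $(z,t)$.

Choose a smooth nondecreasing $\zeta_0$ that is flat at 0, positive for $X>0$, and equal to 1 for $X\ge1$. We require that $|\zeta_0^{(k)}|\lesssim X^{-k-1}\zeta_0$, and that every derivative of $F^\flat$ is $O(X\zeta_0)$. A multiple of $\sum_{n\ge1}\epsilon_n\chi_1(2^nX)$ will do. Here $(\epsilon_n)$ decays faster than every exponential, satisfies $\epsilon_{n+1}\ge2^{-n}\epsilon_n$, and eventually dominates each of the countably many sequences that come from $F^\flat$.

Near the axis let $\zeta=\zeta_0(X/\eta)$, and replace $\mathbf u$ by
$$\mathbf u^\flat+\int_0^y\zeta\,\partial_y(\mathbf u-\mathbf u^\flat)\,dy .$$
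For $X\ge\eta$ this differs from $\mathbf u$ by an $O(\eta)$ symbol independent of $y$. Cut off that difference in $1\le X\le2$, and restore the moments. For small $\eta$, condition $(C_\nu)$ persists on $X\ge\eta$.

On $X\le\eta$, the integral above and its first $(z,t)$-derivatives are $O(X\zeta)$, uniformly in $\eta$. Therefore the new profile satisfies
$$\hat s=(1-\zeta)\hat{\mathcal T}^0/\nu+\zeta\hat s^0+O(X+\varepsilon^2),$$
$$\hat{\mathcal T}-\nu\hat s+\hat E[\mathbf u^\flat]=\zeta\big[\hat{\mathcal T}^0-\nu\hat s^0+O(X+\varepsilon^2)\big].$$
Fix a small $\eta$, and let $q$ be small. Inequality (5.1) holds because it is linear in $\hat s$. For $\hat s=\hat{\mathcal T}^0/\nu$ it says that $\hat s_2^2>2\Omega\hat s_1$. So the profile is unstable on some interval $(0,2X_1]$.

By (5.2), the vector $\mathcal T-\nu s+E[\mathbf u^\flat]$ satisfies (B2) on that interval. Also $(C_\nu)$ holds on any given compact subinterval of $(0,X_*)$, once $q$ is small enough.

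### 5.3. Making the shear unstable

Choose $X_2$ in the outer collar. On $[X_1,X_2]$ the normalized data $(\Omega,s,\mathcal T)$ lie in a compact subset of the set defined by $(C_\nu)$. We write $s$ as the mean of a loop of unstable shears satisfying $(C_\nu)$.

Let $\mu_0=b/a$ and $v_0=|s|^2/(\Omega a)$. Choose $\delta_0>0$ with $\mathcal T\cdot(1,\mu_0)\ge2\nu\Omega+2\delta_0$. Let $I(x)$ be the mean of $e^{x\sin\varphi}$ over $\varphi$. For $\varkappa\ge0$ put
$$\mu(\varphi)=\mu_0+\frac{\delta_0}{\mathcal T_z}\Big(\frac{e^{\varkappa\mathcal T_z\sin\varphi}}{I(\varkappa\mathcal T_z)}-1\Big).$$
This is smooth across $\mathcal T_z=0$. It has mean $\mu_0$, and $\mathcal T\cdot(1,\mu)\ge2\nu\Omega+\delta_0$. Its variance increases from 0 to $\infty$ with $\varkappa$, because $I(2x)/I(x)^2$ increases to $\infty$ with $|x|$. Define
$$v=v_0+\frac a\Omega\operatorname{Var}\mu,\qquad s^*=\frac{v\Omega\,(1,\mu)}{1+\mu^2},\qquad d\varphi'=\frac{a(1+\mu^2)}{v\Omega}\,d\varphi .$$
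Then $\varphi'$ is again an angle. The $\varphi'$-mean of $s^*$ is $s$, and $|s^*|^2=v\Omega s^*_\theta$.

If $v$ were replaced by 2, then $s^*$ would satisfy $(C_\nu)$. The slopes $\mu$ stay bounded while $v\le3$. By compactness there is $\epsilon>0$ such that $s^*$ satisfies $(C_\nu)$ whenever $2<v<2+\epsilon$.

Call $\varkappa$ *good* if $v>2$ and either $\varkappa=0$ or $v<2+\epsilon$. The good values form an interval, and near each data point some constant is good. A partition of unity gives a good $\varkappa$ depending smoothly on the data. For small $\epsilon$, it vanishes near $X_1$ and from the patch onward.

Let $\mathbf S$ be the mean-zero primitive of $s^*-s$ in $\varphi'$. Replace $U_{\tan}$ by $U_{\tan}-k^{-1}r\,\mathbf S(k\log r)$, and restore the moments. The new shear is $s^*+O(1/k)$. The phase is independent of $(z,t)$, so $\mathcal T$ changes by $O(1/k)$. For a large fixed $k$, the profile is unstable and satisfies $(C_\nu)$ on $[X_1,X_2]$.

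Finally put
$$T=\mathcal T-\nu s+\chi(X/X_1)E[\mathbf u^\flat],\qquad P=p+\chi(X/X_1)p_1 .$$
Then (B1) and (B2) hold for small $q$. Near the axis, $R=-\operatorname{Div}(E[\mathbf u]-E[\mathbf u^\flat])$. Near $X_*$, $R=-\nu\partial_z^2U$. Both are $O^*(\zeta)$, and in between $R$ is a symbol of order $-\frac32$. Integrating (3.2) gives the identities in (B3), with $j_0=\int(P-p)\,dy$. ∎

## 6. Supplying the stress by waves

In this section we estimate in *local units*. Near a point where $q\approx Q$, length is measured in units $Q^{1/2}$ and time in units $Q^{1+h}$. In these units:

- the viscosity is $\nu\varepsilon$;
- $U_{\tan}=O(1)$, while $U_r,T=O(\varepsilon)$ and $R,j_0=O(\varepsilon^2)$;
- each $\partial_z$ or $\partial_t$ of a background quantity gains a factor $\varepsilon$.

A function is *negligible* if all its derivatives are $O(q^N)$ for every $N$. Statements about residuals are made modulo negligible terms.

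For each $\delta>0$ we have $\zeta=O(q^\infty)$ on $\{d\le q^\delta\}$. A diagonal argument therefore gives a function $\Lambda(q)$ such that
$$\log^2(1/q)\le\Lambda=q^{-o(1)},\qquad \zeta=O(q^\infty)\ \text{ on }\{d\le2/\Lambda\}.$$
Passing to a majorant, we may assume that $\log\Lambda$ is concave in $\log(1/q)$. Put $L=\Lambda^{C_1}$, where $C_1$ is large. Below, $C$ never depends on $C_1$.

### 6.1. Pulses

Take cutoffs $\chi_\iota$ with $\sum\chi_\iota^2=1$ on $\{d\ge2/\Lambda\}$. We choose them supported in boxes that lie in $\{d>1/\Lambda\}$, have size $L^{-2}$ in $(r,\varepsilon z,\varepsilon t)$, and each meet boundedly many others. The parameters $\varepsilon,\Lambda,L$ are frozen in each box. Each box carries two *pulses*, labelled $\pm$.

Introduce auxiliary variables $(r',t')\in\mathbb R^2$. In all equations, replace $\partial_r$ and $\partial_t$ by
$$\mathsf D_r=\partial_r+\partial_{r'},\qquad \mathsf D_t=\partial_t+\partial_{t'} .$$
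Restricting to $(r',t')=(r,t)$ recovers the original equations.

Let $\kappa=1/100$ and $\mathcal L=\{(i+j\sqrt2,\ i-j\sqrt2):i,j\in\mathbb Z\}$. Nonzero points of $\mathcal L$ and of its dual satisfy $|x_1x_2|\gtrsim1$. This property is invariant under area-preserving diagonal maps.

To each pulse we assign a translate of the rectangle $[-\varepsilon^\kappa,\varepsilon^\kappa]\times[-L,L]$ in $(r',t')$, repeated periodically. In physical units the period lattice is $2^{-n}\mathcal L$. We choose $n$ so that its covolume is about $C_2$ times the area of the rectangle.

For large $C_2$ the copies are disjoint. Neighbouring boxes have nested lattices of bounded index, so they exclude only a fraction $O(1/C_2)$ of the possible translates. Choosing translates one at a time, we make **the supports of distinct pulses disjoint**.

Fix a pulse. On each copy of its rectangle, let $v\in[-L,L]$ be the centred $t'$-coordinate. At the centre of the box, where $r=r_0$, put
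$$\mathbf N=s/|s|,\qquad \mathbf K=\mathbf N^\perp,\qquad \alpha_0=2\Omega a/|s|,\qquad \beta_0=|s|-\alpha_0 .$$
By (B2), $\alpha_0,\beta_0\ge\Lambda^{-C}$. Also by (B2), throughout the box,
$$T\cdot\mathbf N>0,\qquad \frac{|T\cdot\mathbf K|}{T\cdot\mathbf N}\le\sqrt{\alpha_0/\beta_0}\,(1-\Lambda^{-C_0}) \tag{6.1}$$
for a fixed $C_0$.

Let $\sigma_0=\pm\Lambda^{C_0}$, $\ \sigma=\sigma_0(1+v/(2L))$, and $[\sigma]=\sqrt{1+\sigma^2}$. Define $k=\varepsilon^{-1/2+o(1)}$ by $\nu\varepsilon k^2[\sigma_0]^3=\sqrt{\alpha_0\beta_0}$. The phase is
$$\Phi=n_\theta\theta+k_zz+k\sigma_0r-v(n_\theta\Omega+k_zw),\qquad \Big(\frac{n_\theta}{r_0},k_z\Big)=k\Big(\mathbf K+\frac{\sigma_0\mathbf N}{2L|s|}\Big),$$
where $n_\theta$ is then rounded to a nonzero integer. The functions $\Omega,w$ in $\Phi$ are not frozen. Differentiation gives
$$k^{-1}\nabla\Phi=\sigma e_r+\mathbf K+O(\Lambda^C/L),\qquad \partial_v(k^{-1}\nabla\Phi)=O(\Lambda^C/L),$$
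$$(\mathsf D_t+U\cdot\nabla)\Phi=O(\varepsilon^{1/2-o(1)}). \tag{6.2}$$

Call $\partial_r$, $\varepsilon^{-1}\partial_z$, $\varepsilon^{-1}\partial_t$, $\varepsilon^\kappa\partial_{r'}$, $\partial_{t'}$ the *good derivatives*. Write $F\prec W$ if $F$ and each of its iterated good derivatives are $O(\varepsilon^{-\delta}W)$ for every $\delta>0$, uniformly over the pulses. For example, $\nabla\Phi\prec\varepsilon^{-1/2}$, and the left side of (6.2) is $\prec\varepsilon^{1/2}$.

For a wave $\mathbf a\,e^{ij\Phi}$ with $j\neq0$, the principal linearized equation is
$$\partial_v\mathbf a+\mathcal K\mathbf a+\nu\varepsilon j^2|\nabla\Phi|^2\mathbf a+ij\pi\nabla\Phi=\mathbf f,\qquad \mathbf a\cdot\nabla\Phi=0, \tag{6.3}$$
where $\mathcal K\mathbf a=2\Omega\,e_z\times\mathbf a-\mathbf a_r\,s$.

**Lemma 6.1.** *For $j=1$ and $\mathbf f=0$, equation (6.3) has a real solution $\mathbf a_0$ whose length $\mathcal E=|\mathbf a_0|$ has the following properties.*

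1. *$\int\mathcal E^2dv=1$, $\ \mathcal E\le\Lambda^C$, and $\mathbf a_0\prec\mathcal E$. On $|v|\ge L/2$ we have $\mathcal E=O(q^\infty)$.*
2. *$\mathbf a_0$ is a multiple of $e_r-\sigma\mathbf K+\sqrt{\beta_0/\alpha_0}\,[\sigma]\mathbf N+O(\Lambda^C/L)$.*
3. *Let $j\ne0$ and $\mathbf f\prec\varepsilon^m\sqrt\zeta\,\mathcal E$. Then the solution with $\mathbf a(-L)=0$ satisfies $\mathbf a,\ \varepsilon^{-1/2}\pi\prec\varepsilon^m\sqrt\zeta\,\mathcal E$.*

*Proof.* Freeze the coefficients and project $-\mathcal K$ onto $(\sigma e_r+\mathbf K)^\perp$. The resulting operator sends $e_r-\sigma\mathbf K$ to $\beta_0\mathbf N$, and sends $\mathbf N$ to $\alpha_0[\sigma]^{-2}(e_r-\sigma\mathbf K)$. Its eigenvectors are
$$e_r-\sigma\mathbf K\pm\sqrt{\beta_0/\alpha_0}\,[\sigma]\mathbf N,$$
with eigenvalues $\pm g$, where $g=\sqrt{\alpha_0\beta_0}/[\sigma]\ge\Lambda^{-C}$.

Use the projections of these vectors onto $\nabla\Phi^\perp$ as a basis. The homogeneous equation becomes
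$$\partial_v\xi=\big(\operatorname{diag}(g,-g)+O(\Lambda^C/L)-\nu\varepsilon j^2|\nabla\Phi|^2\big)\xi,$$
with a real error matrix independent of $j$. The ratio $\varrho=\xi_-/\xi_+$ satisfies
$$\varrho'=-2g\varrho+O(\Lambda^C/L)(1+\varrho^2).$$
So the cone $|\xi_-|\le\xi_+$ is forward invariant, and the solution with $\xi(-L)=(1,0)$ has $\varrho=O(\Lambda^C/L)$. Let $\mathbf a_0$ be this solution for $j=1$, normalized in $L^2(dv)$. This proves part 2.

For this solution,
$$\partial_v\log\xi_+=\sqrt{\alpha_0\beta_0}\,\big([\sigma]^{-1}-[\sigma]^2[\sigma_0]^{-3}\big)+O(\Lambda^C/L).$$
The main term vanishes at $v=0$, and its derivative is at most $-\Lambda^{-C}/L$. Hence $\mathcal E\le\Lambda^C$ everywhere. On $|v|\ge L/2$ we get $\mathcal E\le\exp(\Lambda^C-\Lambda^{-C}L)\le e^{-\Lambda}$, provided $C_1$ is large.

A matrix that preserves the cone has norm comparable to its expansion of any vector near the axis of the cone. The extra damping for $|j|>1$ is scalar. So, for every $j\ne0$, the propagator from $v'$ to $v\ge v'$ has norm at most $\Lambda^C\mathcal E(v)/\mathcal E(v')$.

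Now apply Duhamel's formula, and then apply it inductively to the differentiated equation, whose coefficients are $\prec1$. This gives $\mathbf a_0\prec\mathcal E$ and the bound on $\mathbf a$ in part 3. The component of (6.3) along $\nabla\Phi$ gives the bound on $\pi$. ∎

### 6.2. Function classes

All corrections are supported in $\{d\ge1/\Lambda\}$. Over each $(z,t)$, they are periodic in $(r',t')$ with respect to the coarsest lattice of the nearby boxes. Vectors are estimated through their cylindrical components. A bar denotes the mean in $\theta$, and $\langle\cdot\rangle$ denotes the mean in $(\theta,r',t')$.

- $\mathcal M^m$ consists of the $\theta$-independent functions $F\prec\varepsilon^m\zeta$.
- $\mathcal W^m$ consists of the real sums $\sum F_je^{ij\Phi}$, over all pulses and a bounded set of $j\ne0$. Each $F_j$ is independent of $\theta$, is supported in its pulse, and satisfies $F_j\prec\varepsilon^m\sqrt\zeta\,\mathcal E$.
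- $\mathcal S^m$ consists of the functions $F(z,t)\prec\varepsilon^m$.

We need four facts.

**(i) Primitives.** Let $F\in\mathcal M^m$ with $\langle F\rangle=0$. Rescale the rectangle to a unit square. The nonzero frequencies then satisfy $|\xi_i|^{-1}\lesssim|\xi|$. So Fourier series give $\partial_{t'}^{-1}F\in\mathcal M^m$ and $\partial_{r'}^{-1}F\in\mathcal M^{m+\kappa}$. The finite sum
$$\mathsf D_r^{-1}F:=\sum_{0\le l<100}(-\partial_r)^l\partial_{r'}^{-l-1}F$$
lies in $\mathcal M^m$, has mean zero, and satisfies $\mathsf D_r\mathsf D_r^{-1}F-F\in\mathcal M^{m+1}$.

If instead $F\in\mathcal M^m$ is independent of $(r',t')$ and $\int F\,dr=0$, then $\int_0^rF\in\mathcal M^m$. To see this, integrate from the nearer endpoint and use the monotonicity of $\zeta$.

**(ii) Linear waves.** Let $\mathbf a,\mathbf f\prec\varepsilon^m\sqrt\zeta\,\mathcal E$ solve (6.3). Define the *completion* of $\mathbf ae^{ij\Phi}$ to be
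$$\mathfrak z=\operatorname{curl}\Big(\chi(v/L)\,\frac{i\nabla\Phi\times\mathbf a}{j|\nabla\Phi|^2}\,e^{ij\Phi}\Big),$$
with pressure $\chi(v/L)\pi e^{ij\Phi}$. It is divergence free, and it differs from $\chi(v/L)\mathbf ae^{ij\Phi}$ by an element of $\mathcal W^{m+1/2-\kappa}$. If $\mathsf L$ is the linearization of $\mathrm{NS}$ at $U$, then
$$\mathsf L\mathfrak z-\mathbf fe^{ij\Phi}\in\mathcal W^{m+1/2-\kappa}. \tag{6.4}$$

Indeed, the errors from $\chi(v/L)$ are negligible by Lemma 6.1. The operator $\mathsf L$ preserves each $\mathcal W^n$, which handles the curl remainder. The phase error (6.2) gains $\varepsilon^{1/2}$. The viscous cross terms and the gradient of the pressure amplitude gain $\varepsilon^{1/2-\kappa}$. All other omitted terms gain at least $\varepsilon^{1-2\kappa}$.

**(iii) Products.** If $\mathfrak z\in\mathcal W^m$ is divergence free and $\mathfrak z'\in\mathcal W^n$, then
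$$\mathfrak z\cdot\nabla\mathfrak z'\in\mathcal W^{m+n-\kappa}+\mathcal M^{m+n-\kappa}.$$
Distinct pulses do not interact. Within one pulse, the large factor $\nabla\Phi$ is removed by the identity $ij\,\mathbf a_j\cdot\nabla\Phi=-\operatorname{div}\mathbf a_j$.

**(iv) Stress.** For the two pulses of a box, let $\mathfrak b_\pm=\chi(r'/\varepsilon^\kappa)\,\mathbf a_0\cos\Phi$, with $r'$ centred on the rectangle. Put
$$H_\pm=\big\langle\chi(v/L)^2\,\mathfrak b_{\pm,r}\,\mathfrak b_{\pm,\tan}\big\rangle .$$
By Lemma 6.1, $|H_\pm|=\varepsilon^{o(1)}$, $\ H_\pm\cdot\mathbf N>0$, and
$$\frac{H_\pm\cdot\mathbf K}{H_\pm\cdot\mathbf N}=\mp\sqrt{\alpha_0/\beta_0}\,\big(1+O(\Lambda^{-2C_0}+\Lambda^C/L)\big).$$
Write $F=F_+H_++F_-H_-$ for any tangential vector $F$. By (6.1) and (B2), $T_\pm\ge\varepsilon^{1+o(1)}\zeta$ and $T_\pm\prec\varepsilon\zeta$.

Let $\mathfrak w_0\in\mathcal W^{1/2}$ be the completion of $\sum\chi_\iota\sqrt{T_\pm}\,\mathfrak b_\pm$. Then
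$$\langle\mathfrak w_{0,r}\mathfrak w_{0,\tan}\rangle-T\in\mathcal M^{3/2-\kappa}. \tag{6.5}$$
Now let $F\in\mathcal M^n$ be independent of $(r',t')$. The completion $\mathfrak z\in\mathcal W^{n-1/2}$ of $\sum\chi_\iota F_\pm\mathfrak b_\pm/(2\sqrt{T_\pm})$ satisfies
$$\langle\mathfrak w_{0,r}\mathfrak z_{\tan}+\mathfrak z_r\mathfrak w_{0,\tan}\rangle-F\in\mathcal M^{n+1/2-\kappa}. \tag{6.6}$$
Both waves satisfy (6.4) with $\mathbf f=0$.

### 6.3. The correction cycle

We consider velocities $u=U+\mathfrak w+\mathbf v$ and pressures $\tilde p$. The fields $\mathfrak w$ and $\mathbf v$ are divergence free, and
$$\mathfrak w-\mathfrak w_0\in\mathcal W^{0.8},\quad \mathbf v_{\tan}\in\mathcal M^{0.9},\quad \mathbf v_r\in\mathcal M^{1.9},\quad \int r^2\langle\mathbf v_\theta\rangle dr=\int r\langle\mathbf v_z\rangle dr=0. \tag{6.7}$$
Let $\mathcal R=\mathrm{NS}(u,\tilde p)$. Integrate the equations in conservation form, and use (B3) and (6.7). This gives
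$$\Big(\int r^2\langle\mathcal R_\theta\rangle dr,\ \int r\langle\mathcal R_z\rangle dr\Big)=\partial_z\mathcal J, \tag{6.8}$$
where
$$\mathcal J=\Big(\int r^2\langle u_\theta u_z-U_\theta U_z\rangle dr,\ \ j_0+\int r\langle u_z^2-U_z^2+\tilde p-P\rangle dr\Big).$$
We say that $(u,\tilde p)$ has *level $m$* if
$$\mathcal R-\bar{\mathcal R}\in\mathcal W^m,\qquad \bar{\mathcal R}\in\mathcal M^{m+1/2},\qquad \mathcal J\in\mathcal S^{m+1/2}.$$

The next two rules follow by expanding the equations and using (iii). On amplitudes, $\mathsf D_r$ costs $\varepsilon^{-\kappa}$, while $\partial_z$ and $\partial_t$ gain $\varepsilon$. Advection of a wave by a mean correction costs $\varepsilon^{-1/2}$.

**Rule W.** Adding a completed wave $\mathfrak z\in\mathcal W^n$, with $n\ge0.8$, changes

- $\mathcal R-\bar{\mathcal R}$ by $\mathsf L\mathfrak z+\mathcal W^{n+0.4}$;
- $\bar{\mathcal R}$ by $\mathcal M^{n+1/2-\kappa}$, and $\mathcal J$ by $\mathcal S^{n+1/2}$;
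- $\langle\mathcal R_{\tan}\rangle$ by $\operatorname{Div}\langle\mathfrak w_{0,r}\mathfrak z_{\tan}+\mathfrak z_r\mathfrak w_{0,\tan}\rangle+\mathcal M^{n+0.8}$.

**Rule M.** Let $n\ge0.9$. Adding a divergence-free $\mathbf z$ and a pressure $\pi$, with $\mathbf z_{\tan},\pi\in\mathcal M^n$ and $\mathbf z_r\in\mathcal M^{n+1}$, changes

- $\mathcal R-\bar{\mathcal R}$ by $\mathcal W^n$;
- $\bar{\mathcal R}_{\tan}$ by $\partial_{t'}\mathbf z_{\tan}+\mathcal M^{n+0.8}$;
- $\bar{\mathcal R}_r$ by $\mathsf D_r\pi-2\Omega\mathbf z_\theta+\mathcal M^{n+0.8}$;
- $\mathcal J$ by $\big(\int r^2\langle w\mathbf z_\theta+r\Omega\mathbf z_z\rangle dr,\ \int r\langle2w\mathbf z_z+\pi\rangle dr\big)+\mathcal S^{n+0.8}$.

**Lemma 6.2.** *A pair of level $m\ge0.9$ can be corrected to level $m+\frac14$, preserving (6.7). The increments lie in classes with index at least $m-\kappa$.*

*Proof.* *Step 1.* Cancel $\mathcal R-\bar{\mathcal R}$ by a wave in $\mathcal W^m$, using Lemma 6.1(3) and (6.4). Afterwards $\mathcal R-\bar{\mathcal R}\in\mathcal W^{m+0.4}$, and $\bar{\mathcal R},\mathcal J$ have index $m+0.49$.

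*Step 2.* By (6.8), the two radial moments of $\langle\mathcal R_{\tan}\rangle$ lie in $\mathcal S^{m+1.49}$. Subtract bumps with these moments and integrate in $r$. This gives
$$\langle\mathcal R_{\tan}\rangle=-\operatorname{Div}F+\mathcal M^{m+1.49},\qquad F\in\mathcal M^{m+0.49}.$$
Add the wave from (6.6), which lies in $\mathcal W^{m-0.01}$. With $n=m+0.48$ we now have
$$\mathcal R-\bar{\mathcal R}\in\mathcal W^{m+0.39},\quad \langle\mathcal R_{\tan}\rangle\in\mathcal M^{m+0.79},\quad \bar{\mathcal R}\in\mathcal M^n,\quad \mathcal J\in\mathcal S^n .$$

*Step 3.* Let $\mathbf y=-\partial_{t'}^{-1}(\bar{\mathcal R}_{\tan}-\langle\mathcal R_{\tan}\rangle)$ and $\Psi=\mathsf D_r^{-1}(r\mathbf y_z)$. Add
$$\mathbf z=(-\Psi_z/r,\ \mathbf y_\theta,\ \mathsf D_r\Psi/r).$$
This field is divergence free and has $\langle\mathbf z\rangle=0$. By Rule M, now $\bar{\mathcal R}_{\tan}\in\mathcal M^{m+0.79}$.

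*Step 4.* Add bumps $\mathbf z_{\tan}$ in the patch, independent of $(r',t')$, together with the pressure
$$\pi=-\mathsf D_r^{-1}(\bar{\mathcal R}_r-\langle\mathcal R_r\rangle)+\int_0^r(2\Omega\mathbf z_\theta-\langle\mathcal R_r\rangle)\,dr .$$
We impose five linear conditions:
$$\int r^2\mathbf z_\theta\,dr=\int r\mathbf z_z\,dr=0,\qquad \int2\Omega\mathbf z_\theta\,dr=\int\langle\mathcal R_r\rangle dr,$$
$$\int r^2(w\mathbf z_\theta+r\Omega\mathbf z_z)\,dr=-\mathcal J_1,\qquad \int r(2w\mathbf z_z-r\Omega\mathbf z_\theta)\,dr=-\mathcal J_2-\tfrac12\int r^2\langle\mathcal R_r\rangle dr .$$
The left sides are the five linearized moments, so there is a solution $\mathbf z_{\tan}\in\mathcal M^n$. The second condition gives a compactly supported stream function, and hence $\mathbf z_r\in\mathcal M^{n+1}$. The third gives $\pi\in\mathcal M^n$. By Rule M, $\bar{\mathcal R}_r$ and $\mathcal J$ now have index $n+0.8$.

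Steps 3 and 4 change $\mathcal R-\bar{\mathcal R}$ only by $\mathcal W^{m+0.48}$. So the new pair has level $m+\frac14$. ∎

To start the cycle, take $u=U+\mathfrak w_0$. By (B3), (6.4), (6.5) and (iii), the quantities $\mathcal R-\bar{\mathcal R}$, $\bar{\mathcal R}$ and $\mathcal J$ have index $0.99$, and $\langle\mathcal R_{\tan}\rangle\in\mathcal M^{1.49}$. Steps 3 and 4, with $n=0.99$, give level $0.9$.

We thus obtain pairs $(u_N,p_N)$ of level $0.9+N/4$ for every $N$. Each step applies a fixed linear operator to the residual and to $\mathcal J$. So all these pairs are defined on one region $q<q_*$.

## 7. Proofs of the main results

**Proof of Theorem 1.** Restrict to $(r',t')=(r,t)$ and return to physical units. Each derivative costs at most a fixed power of $q^{-1}$. So there are exponents $C_l$, independent of $N$, such that the derivatives of order $l$ of $\mathrm{NS}(u_N,p_N)$ are $O(q^{hN/4-C_l})$.

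The field $U$ and every velocity increment are sums of a curl and an axisymmetric swirl. For the $N$-th increment, the potential, the swirl and the pressure obey the same bounds as the residual. Multiply these three by $\chi(q/q_N)$, which preserves the divergence constraint. Choose $q_N\downarrow0$ so fast that their derivatives of order $l\le N$ are at most $2^{-N}q^{hN/8-C_l}$.

The sum $(u,p)$ is locally finite on $\{q>0\}$. Comparing it with $(u_N,p_N)$ for large $N$ shows that $\mathrm{NS}(u,p)$ is negligible on $X\le X_*$. On $X\ge X_*$ it vanishes, by (B1).

Points with $t=0$, $z\in K$ and $r>0$ have neighbourhoods contained in the exterior region. Hence $(u,p)$ is smooth up to $t=0$ away from $\Sigma_0=\{r=0,\ z\in K,\ t=0\}$.

Multiply the total potential, swirl and pressure by a smooth axisymmetric cutoff that equals 1 near $\Sigma_0$. Take it compactly supported in $\{q<q_*,\ t>-\nu\}$. Define $f=\mathrm{NS}(u,p)$. Every derivative of $f$ tends to zero at $\Sigma_0$. So $f$ is smooth on $\{t\le0\}$, and it extends to a $C_c^\infty$ function.

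On $1\le X\le2$, for small $q$, the angular mean of the swirl satisfies
$$\bar u_\theta=(1+o(1))\,r\Omega\asymp q^{-1/2-h}. \tag{7.1}$$
Thus $u$ is unbounded near every point of $\Sigma_0$.

Finally, replace $u$ by $\nu^{-1}u(x,(t-1)/\nu)$, and rescale $p$ and $f$ accordingly. This gives viscosity 1 and blowup time 1, without changing $K$. The energy identity on $[0,1)$ gives assertion 2. ∎

**Proof of Corollary 2.** We use three classical facts. For $L^2$ data and a divergence-free force in $L^2_tH^{-1}_x$, there is a suitable Leray–Hopf solution [CKN, Appendix]. It agrees with a smooth finite-energy solution as long as the latter exists. If the force is smooth with values in every $H^k$, then so is the solution on some subinterval of any given time interval. Replacing $f$ by its Leray projection changes only the pressure, by a smooth function.

(a) Apply Theorem 1 to a self-similar Cantor set $K$ of dimension $d$. The suitable weak solution with the same force equals $u$ for $t<1$. So its singular set contains $\Sigma$.

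In the variables of the construction, the set $\{z:\operatorname{dist}(z,K)<\tau^c\}$ has measure $\gtrsim\tau^{c(1-d)}\ge\tau^{(1-d)/2}$, and $q\asymp\tau$ on it. The angular mean of $|\nabla u|$ is at least $|\bar u_\theta|/r$. So (7.1) gives, for $P\ge1$,
$$\int|u|^Pdx\gtrsim\tau^{\frac{3-d}2-P(\frac12+h)},\qquad \int|\nabla u|^Pdx\gtrsim\tau^{\frac{3-d}2-P(1+h)} .$$
The first bound diverges for $P=3-d$. The second is not integrable in time for $P=(5-d)/2$.

(b) Take the solutions from (a) with dimensions $d_n\to1$. Each is smooth on some time interval after its blowup. Multiply it by a time cutoff that drops to zero in that interval, and absorb the resulting smooth error into the force. Run these solutions one after another. The singular set then has dimension at least $\sup d_n=1$, and at most 1 by [CKN].

(c) Take the magnetic field and its force to be zero. Both Elsässer variables then equal $u$, and suitability in the sense of [CH] reduces to the local energy inequality for $u$. The projected force is divergence free and locally bounded, so it satisfies the Morrey hypotheses of [CH]. ∎

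## References

[CH] D. Chamorro, J. He, *On the partial regularity theory for the MHD equations*, arXiv preprint, 2020.

[CKN] L. Caffarelli, R. Kohn, L. Nirenberg, *Partial regularity of suitable weak solutions of the Navier–Stokes equations*, Comm. Pure Appl. Math. 35 (1982), 771–831.

[CL] H. J. Choe, J. L. Lewis, *On the singular set in the Navier–Stokes equations*, J. Funct. Anal. 175 (2000).

[GG] G. P. Galdi, F. Gazzola, *Blow-up and uniqueness of Leray–Hopf solutions to forced Navier–Stokes equations*, arXiv:2606.15189.

[H] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer.

[HX] C. He, Z. Xin, *Partial regularity of suitable weak solutions to the incompressible magnetohydrodynamic equations*, J. Funct. Anal. 227 (2005).

[LR1] Z. Lei, X. Ren, *Quantitative partial regularity of the Navier–Stokes equations and applications*, Adv. Math. 445 (2024).

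[LR2] Z. Lei, X. Ren, *Finite-time blowup for Navier–Stokes with smooth forcing*, Parts I and II, arXiv:2609.35406 and arXiv:2611.06869.

[LR3] Z. Lei, X. Ren, *A simplified proof of finite-time blowup of Navier–Stokes with smooth forcing*, arXiv:2611.41379.

[LS] S. Leibovich, K. Stewartson, *A sufficient condition for the instability of columnar vortices*, J. Fluid Mech. 126 (1983).

[O] OpenAI, *Finite time blowup for Navier–Stokes*, manuscript, September 2026.

[Oż] W. S. Ożański, *On weak solutions to the Navier–Stokes inequality with internal singularities*, arXiv:1709.00602.

[S] V. Scheffer, *Nearly one dimensional singularities of solutions to the Navier–Stokes inequality*, Comm. Math. Phys. 110 (1987).
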